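\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{notation}[equation]{Notation}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sF}{\mathcal F}
\newcommand{\oo}{\mathfrak o}
\newcommand{\bp}{\mathbf p}
\newcommand{\bd}{\mathbf d}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
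\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\hilb}{hilb}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\chr}{char}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\uEnd}{\underline{\End}}
\newcommand{\uExt}{\underline{\Ext}}

\title{Blowing down lines and the classification of elliptic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Elliptic algebras are noncommutative versions of the anticanonical rings of del Pezzo surfaces. Rogalski, Sierra and Stafford showed that a line module over such an algebra can be contracted if it satisfies a numerical condition modelled on having self-intersection $-1$. We prove that every line module can be contracted, and we determine where repeated contraction ends. An elliptic algebra of degree at least three is a polynomial ring over a twisted homogeneous coordinate ring, a blowup of a Sklyanin algebra at six or fewer points, or a noncommutative quadric. We also decide exactly when a one-point blowup is smooth.
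\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\kk$ of arbitrary characteristic. An elliptic curve $E$, an invertible sheaf $\sM$ of degree $d$ and an automorphism $\tau$ of infinite order determine a twisted homogeneous coordinate ring $B=B(E,\sM,\tau)$. An \emph{elliptic algebra of degree $d$} is a connected graded algebra $R$ with a central nonzerodivisor $g\in R_1$ such that $R/gR=B$. As in \cite{RSS}, the inequality $d\geq3$ is part of the definition, and we claim nothing about degrees $1$ and $2$. One regards the category $\qgr R$ of noetherian graded modules modulo finite-dimensional ones as a surface on which $E$ is an anticanonical curve.

The commutative picture is classical. A surface with a smooth elliptic curve as an anticanonical hyperplane section is either a cone over that curve or a possibly singular del Pezzo surface; see \cite[\S9]{Pi}. In the second case the degree is at most $9$, and contracting lines leads to the plane or a quadric. Our aim is to prove the same for elliptic algebras.

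The relevant operations are available. The \emph{blowup} $R(q)\subset R$ at a point $q\in E$ is an elliptic algebra of degree $d-1$ \cite{Ro,RSSblowup}. It has an exceptional \emph{line module}, that is, a cyclic graded module with Hilbert series $(1-s)^{-2}$. The main theorem of Rogalski, Sierra and Stafford \cite[Theorem~1.4]{RSS} reverses this construction. It says that a line module $L=R/J$ is the exceptional line of a blowup provided that
\begin{equation}\label{star}\tag{$*$}
\hilb\uEnd_R(J)=\hilb R.
\end{equation}
This holds when the self-intersection $(L\cdot L)$ is $-1$. Our first result removes the hypothesis altogether.

\begin{theorem}[Theorem~\ref{thm:contract} and Corollary~\ref{cor:minusone}]\label{intro1}
Let $L$ be any line module over an elliptic algebra $R$.
\begin{enumerate}
\item Condition \eqref{star} holds. Hence $R=\wt R(q)$ for an elliptic algebra $\wt R$ and a point $q\in E$, and $L$ is the exceptional line of this blowup.
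\item If $\qgr R$ is smooth, meaning that it has finite homological dimension, then $(L\cdot L)=-1$.
\end{enumerate}
\end{theorem}

Part (2) was conjectured in \cite[Remark~7.12(2)]{RSS}. It fails without smoothness \cite[Corollary~10.10]{RSS}, but part (1) needs no such assumption.

Theorem~\ref{intro1} does not say that $R$ has any lines, or that a sequence of contractions must stop. Both questions are answered by the next result. We call $R$ a \emph{cone} if $R\to B$ splits as a map of graded algebras, so that $R\cong B[g]$. A \emph{Sklyanin elliptic algebra} is the third Veronese ring of a three-dimensional Sklyanin algebra. It has degree $9$.

\begin{theorem}[Theorem~\ref{thm:class} and Proposition~\ref{prop:quadric}]\label{intro2}
Let $R$ be an elliptic algebra of degree $d$. Exactly one of the following holds.
\begin{enumerate}
\item $R$ is a cone.
\item $d\leq9$ and $R\cong T(\bp)$ is the blowup of a Sklyanin elliptic algebra $T$ at an effective divisor $\bp$ of degree $9-d$.
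\item $d=8$ and $R$ has no line modules. In this case $R$ is obtained from some $T(p_1+p_2)$ by contracting a line.
\end{enumerate}
If $\chr\kk\neq2$, the algebras in {\rm(3)} are precisely the second Veronese rings of Van den Bergh's quadrics.
\end{theorem}

We call the algebras in (3) \emph{quadrics} in every characteristic.

\begin{corollary}\label{intro3}
Let $R$ be an elliptic algebra of degree $d$ that is not a cone. Every maximal sequence of contractions starting from $R$ has at most $9-d$ steps and ends at a Sklyanin elliptic algebra or a quadric. Moreover, $R$ is birational to a Sklyanin algebra.
\end{corollary}

The existence of such minimal models is conjectured in the introduction to \cite{RSSmin}. Cones have to be excluded, since they can be blown down indefinitely. The function skewfield of a cone is $\kk(E)(t;\tau)$, so the corollary also shows that every elliptic algebra satisfies Artin's conjecture \cite{Ar} on the birational classification of noncommutative surfaces.

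Our last result proves \cite[Conjecture~9.9]{RSS} together with its converse. It can be stated as a criterion for smoothness.

\begin{theorem}[Theorem~\ref{thm:smooth}]\label{intro4}
Let $R$ be an elliptic algebra of degree at least $4$ and let $q\in E$. Then $\qgr R(q)$ is smooth if and only if $\qgr R$ is smooth and no line module over $R$ has divisor $\tau q$.
\end{theorem}

The closest earlier work on Theorem~\ref{intro2} is that of Rains \cite{Ra}. He studies filtered deformations of a class of algebras that includes $B$, embeds their moduli in weighted projective spaces, and computes the moduli in many cases. He also constructs deformations from noncommutative del Pezzo surfaces and conjectures that this construction is exhaustive. Theorem~\ref{intro2} is the ring-theoretic form of that statement for the algebras $B$ above. Our treatment of degrees at most $5$ follows his point of view and overlaps with his computations, and we do not claim that case as new. For degree $3$ see also Etingof and Ginzburg \cite{EG}. Van den Bergh asked whether noncommutative cubic surfaces are six-point blowups \cite{VdB}, and a blowdown theorem for them has been announced by Ingalls, Okawa, Sierra and Van den Bergh \cite{IOSV}. Noncommutative Cremona transformations, and the passage from quadrics to planes, are constructed in \cite{PV,RSSII}. We obtain the versions needed here, for arbitrary positions of the points, by a different argument.

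The proof of Theorem~\ref{intro1} realises $R[g^{-1}]_0$ as a ring of formal difference operators on $E$ and puts it in a standard form along each $\tau$-orbit. This is close in spirit to the completions of \cite[Chapter~5]{VdB}. The obstruction to \eqref{star} then becomes an alternating form whose radical contains a hyperplane, so it vanishes. The use of residues to obtain a parity statement is modelled on \cite{Mu}.

Section~\ref{BASIC} collects the results that we quote, and Section~\ref{HOCH} computes some Hochschild cohomology of $B$. Theorem~\ref{intro1} is proved in Section~\ref{DOWN}. Section~\ref{DIV} locates the lines on a blowup. The classification is carried out for $d\leq5$ in Section~\ref{LOW} and in general in Section~\ref{CLASS}. Section~\ref{SMOOTH} deals with smoothness.

\section{Basic concepts}\label{BASIC}

In this section we fix notation and state the known facts that will be used. Numbered references to \cite{RSS} are to the arXiv version. Modules are right modules unless we say otherwise. Underlined $\Hom$ and $\Ext$ groups are graded, and $M[n]_m=M_{n+m}$.

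Since $\tau$ has infinite order, it is a translation. Put $K=\kk(E)$ and $Q=K[t,t^{-1};\tau]$, where $tf=f^\tau t$ and $f^\tau=f\circ\tau$. Regard $\sM$ as a subsheaf of $K$. Define $\sM_n$ for $n\in\ZZ$ by $\sM_1=\sM$ and $\sM_{m+n}=\sM_m\sM_n^{\tau^m}$. Then
\[
B=\bigoplus_nH^0(E,\sM_n)t^n\subset Q.
\]
This is a noetherian domain generated in degree one, and $\qgr B\simeq\coh E$ \cite{AV}. The multiplication map on the sections of two invertible sheaves of degree at least $2$ is surjective, unless they are isomorphic and of degree $2$ \cite[Lemma~2.3]{RSS}. The point module of $p\in E$ is $M_p=B/H^0(E,\sM(-p))tB$. Its proper graded factors are finite-dimensional.

An elliptic algebra $R$ is also a noetherian domain generated in degree one \cite[Proposition~4.3]{RSS}. A bar denotes reduction modulo $g$, and $M^\circ=M[g^{-1}]_0$. The ring $A=R^\circ$ is filtered by $A_{\leq n}=R_ng^{-n}$, with $\gr A=B$. A graded isomorphism of elliptic algebras is \emph{over $E$}, written $R\cong_ER'$, if it preserves $\kk g$ and induces the identity on $K$. Such isomorphisms are compatible with divisors of modules and with blowing up and down.

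\begin{proposition}[{\cite[Lemmas~2.5, 5.2, 5.6, 5.8 and 6.3]{RSS}}]\label{prop:lines}
Let $L=R/J$ and $L'$ be line modules.
\begin{enumerate}
\item $L$ is $g$-torsionfree and $2$-critical, and $L/Lg\cong M_p$ for a point $p=\Div L$.
\item $J=J_1R$, $\uExt^1_R(J,R)=0$ and $J/Jg=\ov J=\bigoplus_nH^0(E,\sM_n(-p))t^n$. Moreover $\uEnd_B(\ov J)=B(E,\sM(-p+\tau^{-1}p),\tau)$.
\item $\uEnd_R(L)=\kk[g]$. If $\uHom_R(L,L')\neq0$, then $\Div L=\tau^j\Div L'$ for some $j\geq0$ and $\uHom_R(L,L')\cong\kk[g][-j]$. Also $\Hom_A(L^\circ,L'^\circ)=\uHom_R(L,L')^\circ$.
\item $L^\vee=\uExt^1_R(L,R)[1]$ is a left line module, and $\uHom_R(L,L')\cong\uHom_R(L'^\vee,L^\vee)$.
\end{enumerate}
\end{proposition}

For an effective divisor $\bp$ of degree at most $d-3$, the blowup $R(\bp)$ is the subalgebra generated by $\{x\in R_1:\bar x\in H^0(E,\sM(-\bp))t\}$.

\begin{proposition}[{\cite[Theorem~1.1]{RSSblowup}, \cite[\S8]{RSS}}]\label{prop:blowup}
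\leavevmode
\begin{enumerate}
\item $R(\bp)$ is elliptic, with factor $B(E,\sM(-\bp),\tau)$ and the same graded quotient ring as $R$. Also $R(\bp+\bp')=R(\bp)(\bp')$.
\item The exceptional line module $L_q=R(q)/J_q$ has divisor $\tau q$. We have
\[
\uEnd_{R(q)}(J_q)=R(\tau q),\qquad R=\uHom_{R(q)}(J_q,R(q))\,R(q).
\]
In particular, $R(q)$ and $L_q$ determine $R$. The bimodule $R/R(q)$ is $\bigoplus_{i\geq1}L_q[-i]$ on the right and $\bigoplus_{i\geq1}L_q^\vee[-i]$ on the left.
\item If $R(q)/J$ is a line module, then $\wt J=\uHom_{R(q)}(J_q,J)R(q)$ is a right ideal of $R$ containing $J$, and $\wt J/J$ is a direct sum of shifts of $L_q$.
\item If a line module $L$ over $R$ satisfies \eqref{star}, then $R=\wt R(q)$ and $L=L_q$ for an elliptic algebra $\wt R$.
\end{enumerate}
\end{proposition}

\begin{example}\label{eg:skl}
Fix a translation $\sigma$ with $\sigma^3=\tau$, and let $\sL$ be invertible of degree $3$. The Sklyanin algebra $S=S(E,\sL,\sigma)$ is noetherian of global dimension $3$, with Hilbert series $(1-s)^{-3}$. It has a regular normal element $g\in S_3$ with $S/gS=B(E,\sL,\sigma)$ \cite[Theorems~6.8 and 8.1]{ATV}. This element is central. For characteristic zero see \cite{ST}. The general case follows by lifting $(E,\sL,\sigma)$ to the Witt vectors, over which $S$ is flat because both fibres have the same Hilbert series. We call $T=S^{(3)}$ the \emph{Sklyanin elliptic algebra of class $h=[\sL]$}. Its sheaf is $\sL_3=\sL\otimes\sL^\sigma\otimes\sL^{\sigma^2}$.
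\end{example}

Over a cone, every point $p$ is the divisor of a line module, namely $M_p[g]$. Blowups of cones are clearly cones. We will need a converse.

\begin{lemma}\label{lem:cone}
If $R$ has degree at least $5$ and $R(q)$ is a cone, then $R$ is a cone.
\end{lemma}

\begin{proof}
We show that $M_p[g]$ is the only line module with divisor $p$ over a cone $B[g]$ of degree at least $4$. This suffices by Proposition~\ref{prop:blowup}(2), since $B[g]$ is the blowup of a cone at $\tau^{-1}p$.

Let $J$ be the ideal of such a line module, and put $W=H^0(E,\sM(-p))t$. Then $J_1=\{b-\lambda(b)g:b\in W\}$ for some $\lambda\in W^*$. Suppose that $\lambda\neq0$, and let $U=\ker\lambda=J_1\cap B_1$. If $\sum b_ic_i=0$ with $b_i\in W$ and $c_i\in B_1$, then $g\sum\lambda(b_i)c_i\in J$, so $\sum\lambda(b_i)c_i\in U$. Hence $bc\mapsto\lambda(b)c+U$ defines a surjection from $WB_1/UB_1$ onto the two-dimensional space $B_1/U$.

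If the hyperplane $U\subset W$ has a base point $r$, then $U=H^0(E,\sM(-p-r))t$ and $\dim WB_1/UB_1=1$. Otherwise $U$ contains a base-point-free pencil. The pencil trick then gives $UB_1=WB_1$, because $H^1(E,\sM^\tau\otimes\sM(-p)^{-1})=0$. Both cases are impossible, so $\lambda=0$.
\end{proof}

\section{Hochschild cohomology}\label{HOCH}

In this section we localise $B$ at the orbits of $\tau$, and use this to compute the groups that control its elliptic algebras.

\begin{notation}\label{not:orbit}
The letter $\oo$ denotes a $\tau$-orbit in $E$. For an invertible subsheaf $\sF\subset K$ put $\sF(\oo)=\bigcap_{p\in\oo}\sF_p$. Set
\[
C_\oo=\sO_E(\oo),\qquad B_\oo=\bigoplus_{n\in\ZZ}\sM_n(\oo)t^n\subset Q.
\]
Fix a nonzero invariant differential $\omega$. For $f\in K$ put $\res_\oo f=\sum_{p\in\oo}\res_p(f\omega)$, and define $\tr_\oo(\sum f_nt^n)=\res_\oo f_0$.
\end{notation}

Since $\res_\oo f^\tau=\res_\oo f$, we have $\tr_\oo(xy)=\tr_\oo(yx)$ on $Q$. Clearly $\tr_\oo(B_\oo)=0$, and $\sum_\oo\tr_\oo=0$ by the residue theorem.

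There are infinitely many orbits, as distinct torsion points lie on distinct orbits. It follows that an invertible sheaf of degree at least $2$ has a global section with no zeros on $\oo$. We can therefore clear the poles of any homogeneous element of $B_\oo$, on either side, by a homogeneous element of $B$ that is a unit in $B_\oo$. Thus $B_\oo$ is a left and right Ore localisation of $B$. The ring $C_\oo$ is a principal ideal domain whose maximal ideals are the points of $\oo$, and $K/\sF(\oo)=\bigoplus_{p\in\oo}K/\sF_p$.

Resolving each $\sM_n$ by principal parts and applying Serre duality gives an exact sequence of graded $B$-bimodules
\begin{equation}\label{cousin}
0\to B\to Q\to\bigoplus_\oo Q/B_\oo\to B^*\to0.
\end{equation}
Here $B^*$ is the graded dual, and the last map sends $(y_\oo)$ to $b\mapsto\sum_\oo\tr_\oo(y_\oo b)$. We write $\HH^i(B,N)_m$ for Hochschild cohomology computed with homogeneous cochains of degree $m$.

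\begin{lemma}\label{lem:vanish}
If $m\neq0$, then $\HH^i(B,Q)_m=\HH^i(B,Q/B_\oo)_m=0$ for all $i$.
\end{lemma}

\begin{proof}
Write $\Lambda=B_\oo$ and $C=C_\oo$, and let $N$ be $Q$ or $Q/B_\oo$. Since $N$ is a bimodule over the Ore localisation $\Lambda$, we have $\HH^i(B,N)_m=\HH^i(\Lambda,N)_m$. Choose a unit $z\in\Lambda_1$, so that $\Lambda=C[z,z^{-1};\tau]$. There is an exact sequence of graded bimodules
\[
0\to\Lambda\otimes_C\Lambda\to\Lambda\otimes_C\Lambda\to\Lambda\to0,
\]
whose first map is $a\otimes b\mapsto a\otimes b-az\otimes z^{-1}b$. As $\Lambda$ is free over $C$ on both sides, it suffices to show that $\Ext^i_{C\otimes C}(C,N_m)=0$ for all $i$.

For $f\in C$, the element $f\otimes1-1\otimes f$ kills $C$, while $f^{\tau^m}\otimes1-1\otimes f$ kills $N_m$. So $(f-f^{\tau^m})\otimes1$ kills these Ext groups. The elements $f-f^{\tau^m}$ generate the unit ideal of $C$, because $\tau^m$ has no fixed points.
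\end{proof}

\begin{proposition}\label{prop:HH}
For $m\geq1$ we have $\HH^1(B,B)_{-m}=0$. Put $H_m=\HH^2(B,B)_{-m}$ and $H=\bigoplus_{m\geq1}H_m$.
\begin{enumerate}
\item $H_m\cong(B_m/[B,B]_m)^*$.
\item If $d\geq5$, then $H=H_1$ has dimension $d$.
\item If $d\in\{3,4,5\}$, then $\dim H\leq10-d$.
\end{enumerate}
\end{proposition}

\begin{proof}
As $B$ is finitely generated, $\HH^0(B,-)$ and $\HH^1(B,-)$ commute with direct sums. So \eqref{cousin} and Lemma~\ref{lem:vanish} give
\[
\HH^1(B,B)_{-m}\cong\HH^0(B,Q/B)_{-m}=0,\qquad H_m\cong\HH^1(B,Q/B)_{-m}\cong\HH^0(B,B^*)_{-m}.
\]
This proves the first assertion and (1). In particular $\dim H_1=d$.

Let $m\geq2$, and consider the map $B_1\otimes B_{m-1}\to B_m\oplus B_m$ given by $a\otimes b\mapsto(ab,ba)$. If $\phi\in H_m$, then $(\phi,-\phi)$ vanishes on its image. The map restricts sections of $\sM\boxtimes\sM_{m-1}$ to the disjoint curves $\Delta=\{(x,\tau x)\}$ and $\Delta'=\{(\tau^{m-1}x,x)\}$ in $E\times E$. Therefore
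\[
\dim H_m\leq h^1(\sN),\qquad\text{where }\sN=(\sM\boxtimes\sM_{m-1})(-\Delta-\Delta').
\]
Put $e=(m-1)d$. Then $\chi(\sN)=\frac12\sN^2=(d-2)(e-2)-4$. The degree of $\sN$ on a fibre $G=E\times\{y\}$ is $d-2>0$, so $h^2(\sN)=0$.

If $\sN^2>0$, then $\sN$ is ample and $h^1(\sN)=0$. This leaves $(d,m)=(3,2)$, $(3,3)$ and $(4,2)$. Recall that an effective divisor on an abelian surface has nonnegative square. In the first case $\chi(\sN)=-3$, so $h^0(\sN)=0$ and $h^1(\sN)=3$. In the other two $\chi(\sN)=0$ and $\sN(-G)^2<0$, so $h^1(\sN)=h^0(\sN)\leq h^0(\sN|_G)=d-2$. Hence $\dim H\leq3+3+1$ for $d=3$, and $\dim H\leq4+2$ for $d=4$.
\end{proof}

\section{Blowing down an arbitrary line}\label{DOWN}

In this section we prove Theorem~\ref{intro1}. Let $\wh Q=K((t^{-1};\tau))$, filtered by degree in $t$. For $0\neq y\in\wh Q$, write $\bar y\in Q$ for its leading term. Let $\wh B_\oo\subset\wh Q$ be the ring of series all of whose terms lie in $B_\oo$.

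Choose a graded linear section $\varsigma:B\to R$, and write
\begin{equation}\label{mu}
\varsigma(a)\varsigma(b)=\sum_{m\geq0}\varsigma(\mu_m(a,b))g^m.
\end{equation}
Here $\mu_m$ is a $2$-cochain of degree $-m$, and $\mu_0$ is the product of $B$. This identifies $A=R^\circ$ with the vector space $B$ under the product $\sum\mu_m$.

\begin{proposition}\label{prop:embed}
There is a filtered embedding $A\subset\wh Q$ inducing the inclusion $\gr A=B\subset Q$. For each $\oo$ there is $u_\oo\in1+\wh Q_{\leq-1}$ such that
\[
A\subseteq A_\oo:=u_\oo^{-1}\wh B_\oo u_\oo.
\]
For any fixed $n$, we may take $u_\oo\in1+\wh Q_{\leq-n}$ for all but finitely many $\oo$.
\end{proposition}

\begin{proof}
We seek a homomorphism $\iota=\sum_{m\geq0}\iota_m$, where $\iota_m:B\to Q$ has degree $-m$ and $\iota_0$ is the inclusion. The condition to be met is
\begin{equation}\label{iota}
\sum_{i+j=m}\iota_i(\mu_j(a,b))=\sum_{i+j=m}\iota_i(a)\iota_j(b)\qquad(m\geq1).
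\end{equation}
Once $\iota_0,\dots,\iota_{m-1}$ are chosen, associativity makes the obstruction to finding $\iota_m$ a class in $\HH^2(B,Q)_{-m}$. This group is zero by Lemma~\ref{lem:vanish}.

Suppose that $\iota_0,\dots,\iota_{m-1}$ take values in $B_\oo$. By \eqref{iota}, $\iota_m$ induces a derivation $B\to Q/B_\oo$ of degree $-m$. By Lemma~\ref{lem:vanish} this is $a\mapsto ay-ya$ for some $y\in Q_{-m}$, and we take $y=0$ if the derivation is zero. After conjugating $\iota$ by $1+y$, the map $\iota_m$ also takes values in $B_\oo$. The product of these corrections converges to $u_\oo$.

For almost all $\oo$ we have $\iota_m(B_1)\subset B_\oo$ for every $m<n$. For such $\oo$ the first $n-1$ derivations vanish on $B_1$, and so are zero.
\end{proof}

The ring $A_\oo$ is complete, with $\gr A_\oo=B_\oo$. Right ideals become principal over it, in the following sense.

\begin{lemma}\label{lem:principal}
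Let $A'=R(\bp)^\circ$, where $\bp$ is disjoint from $\oo$ and may be zero. Let $I$ be a right ideal of $A'$, and suppose that $0\neq j\in I$ satisfies $\gr I\subseteq\bar jB_\oo$. Then $I\subseteq jA_\oo$.
\end{lemma}

\begin{proof}
The localisation of $\gr A'$ at $\oo$ is also $B_\oo$. So, given $0\neq y\in I$, there are $b,c\in A'$ such that $\bar y\bar c=\bar j\bar b$ and $\bar c$ is a unit of $B_\oo$. By completeness $c$ is a unit of $A_\oo$. Put $y'=yc-jb\in I$. Then $y=jbc^{-1}+y'c^{-1}$ and $\deg(y'c^{-1})<\deg y$. Repeating the argument with $y'$, we see that $y$ lies in the closure of $jA_\oo$, which is $jA_\oo$.
\end{proof}

The next lemma is the source of the parity statement that we need.

\begin{lemma}\label{lem:residue}
Let $a_0\in K$. For each $\oo$ let $f_\oo\in K$ and $b_\oo\in C_\oo$ satisfy $a_0-b_\oo=f_\oo^\tau-f_\oo$, with $f_\oo\in C_\oo$ for almost all $\oo$. Then
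\[
\theta:=\sum_\oo\res_\oo(f_\oo^\tau a_0-f_\oo b_\oo)=0.
\]
\end{lemma}

\begin{proof}
We omit the subscript $\oo$. If $\chr\kk\neq2$, it is enough to take residues in $(a_0-f^\tau)^2=(b-f)^2$. The following argument works in all characteristics.

The family $f$ determines $(a_0,b)$ up to a common constant, which does not affect $\theta$. Adding to $f$ a family $c$ with $c_\oo\in C_\oo$ fixes $a_0$ and adds $c-c^\tau$ to $b$. This changes $\theta$ by
\[
\sum\res_\oo\bigl(c^\tau a_0-f(c-c^\tau)\bigr)=\sum\res_\oo\bigl((cf)^\tau-cf\bigr)=0.
\]
Adding one function $w\in K$ to every $f_\oo$ fixes $b$ and adds $w^\tau-w$ to $a_0$. By the residue theorem, this changes $\theta$ by
\[
\sum\res_\oo\bigl(f^\tau(w^\tau-w)-wb\bigr)=\sum\res_\oo\bigl((wf)^\tau-wf\bigr)=0.
\]
So $\theta$ is a homogeneous quadratic function of the class of $f$ in $H^1(E,\sO_E)\cong\kk$. It suffices to treat one nonzero class.

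Write $\tau x=x+\xi$. Let $a_0$ have simple poles at $0$ and $-\xi$ and no other poles. It has degree two, so $a_0(x)=a_0(-\xi-x)$. On the orbit of $0$, choose $f$ regular away from $0$ and such that $f+a_0$ vanishes at $0$ and $f(\xi)=0$. Take $f=0$ on the other orbits. The residues of $a_0$ sum to zero, so $b=a_0+f-f^\tau$ is regular on the orbit of $0$. Also $b$ and $f^\tau$ vanish at $0$. Hence the only contribution to $\theta$ is from $f^\tau a_0$ at $-\xi$, and
\[
\theta=\res_{x=0}\bigl(f(x)a_0(x-\xi)\,\omega\bigr)=-\res_{x=0}\bigl(a_0(x)a_0(-x)\,\omega\bigr).
\]
The even function $a_0(x)a_0(-x)$ is rational in the Weierstrass coordinate $\wp$ and has a double pole at $0$. It is therefore a multiple of $\wp$ plus a function regular at $0$. Finally $\res_0(\wp\omega)=0$, since $\wp$ has no other pole.
\end{proof}

\begin{lemma}\label{lem:even}
Let $B'=B(E,\sM',\tau)$. Suppose we are given $v_\oo\in1+\wh Q_{\leq-1}$, almost all of which lie in $1+\wh Q_{\leq-3}$. Let $W$ be the set of $a\in B'_1$ for which there is $\hat a\in a+\wh Q_{\leq0}$ with
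\[
v_\oo\hat av_\oo^{-1}\in\wh B'_\oo+\wh Q_{\leq-2}\qquad\text{for all }\oo.
\]
Then $W$ is a subspace of even codimension in $B'_1$.
\end{lemma}

\begin{proof}
Write $v_\oo=1+y_\oo+z_\oo+\cdots$ and $\hat a=a+a_0+a_{-1}+\cdots$ in decreasing degree. We require $b_\oo\in C_\oo$ and $b'_\oo\in(B'_\oo)_{-1}$ such that $v_\oo\hat a\equiv(a+b_\oo+b'_\oo)v_\oo$ modulo $\wh Q_{\leq-2}$. In degrees $0$ and $-1$ this says that
\[
a_0-b_\oo=ay_\oo-y_\oo a,\qquad b'_\oo-a_{-1}=y_\oo a_0-b_\oo y_\oo+z_\oo a-az_\oo.
\]
We apply \eqref{cousin} to $B'$. Since $\tr_\oo(ay_\oo-y_\oo a)=0$, the first system has a solution, which is unique up to a common constant. The second is then solvable if and only if
\[
\beta(a,c):=\sum_\oo\tr_\oo\bigl((y_\oo a_0-b_\oo y_\oo+z_\oo a-az_\oo)c\bigr)
\]
vanishes for all $c\in B'_1$. The constant does not affect $\beta$, so $\beta$ is a bilinear form on $B'_1$ with left kernel $W$.

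Put $f_\oo=y_\oo a\in K$, so that $ay_\oo=f_\oo^\tau$. The trace property gives $\beta(a,a)=\sum\res_\oo(f_\oo^\tau a_0-f_\oo b_\oo)$, which is zero by Lemma~\ref{lem:residue}. Thus $\beta$ is alternating, and its rank is even.
\end{proof}

\begin{theorem}\label{thm:contract}
Every line module $L=R/J$ over an elliptic algebra satisfies \eqref{star}, and so can be blown down.
\end{theorem}

\begin{proof}
Put $p=\Div L$ and $I=J^\circ$, so that $\gr I=\ov J$. Let $B'=\uEnd_B(\ov J)$, which is a twisted homogeneous coordinate ring of degree $d$. If $p\notin\oo$, put $j_\oo=1$. If $p\in\oo$, choose $j_\oo\in I_{\leq1}$ whose leading coefficient generates $\sM(-p)$ along $\oo$. Then $I\subseteq j_\oo A_\oo$ for every $\oo$, by Lemma~\ref{lem:principal}, and
\[
\bigcap_\oo\bar j_\oo B_\oo=\ov J,\qquad\bar j_\oo B_\oo\bar j_\oo^{-1}=B'_\oo.
\]
Set $F_\oo=j_\oo A_\oo j_\oo^{-1}$ and $v_\oo=\bar j_\oo u_\oo j_\oo^{-1}$. Then $F_\oo=v_\oo^{-1}\wh B'_\oo v_\oo$, and Lemma~\ref{lem:even} applies to the $v_\oo$.

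Since $Ij_\oo\subseteq I\subseteq j_\oo A_\oo$, we have $I\subseteq F_\oo$. So the subspace $W$ of that lemma contains $\ov J_1$, which has codimension one in $B'_1$. By parity, $W=B'_1$.

Fix $a\in B'_1$ and a corresponding $\hat a$. It lies in $F_\oo+\wh Q_{\leq-2}$ for every $\oo$. For $y\in I_{\leq n}$ we obtain
\[
\hat ay\in\bigcap_\oo\bigl(j_\oo A_\oo+\wh Q_{\leq n-2}\bigr)=I+\wh Q_{\leq n-2}.
\]
To see the equality, note that an element of the intersection of degree greater than $n-2$ has its leading term in $\ov J$. We can therefore lower its degree by subtracting an element of $I$.

Thus left multiplication by $\hat a$ gives maps $I_{\leq n}\to I_{\leq n+1}/I_{\leq n-2}$. Together they form an $R$-linear map $J\to J/Jg^3$ of degree one, which reduces to $a$ modulo $g$. The obstruction to lifting it to $\uEnd_R(J)$ lies in $\uExt^1_R(J,J)_{-2}$. Since $\uExt^1_R(J,R)=0$, this group is a factor of $\uHom_R(J,L)_{-2}$. That group is zero because $J=J_1R$ and $L_{-1}=0$.

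The image of $\uEnd_R(J)\to B'$ therefore contains $B'_1$, so this map is surjective. Its kernel is $g\uEnd_R(J)$. Hence $\hilb\uEnd_R(J)=(\hilb B')/(1-s)=\hilb R$. Now apply Proposition~\ref{prop:blowup}(4).
\end{proof}

Following \cite[Definition~6.11]{RSS}, put $(L\cdot L)=\dim\Ext^1_A(L^\circ,L^\circ)-\dim\Hom_A(L^\circ,L^\circ)$.

\begin{corollary}\label{cor:minusone}
If $\qgr R$ is smooth, then $(L\cdot L)=-1$ for every line module $L$.
\end{corollary}

\begin{proof}
When $\qgr R$ is smooth, this equality is equivalent to \eqref{star} by \cite[Proposition~1.3(1)]{RSS}.
\end{proof}

\section{Divisors of lines on a blowup}\label{DIV}

In this section we restrict the possible divisors of line modules. We also show that the exceptional line at a general point is determined by the orbit of its divisor.

Let $\Pic_\tau$ be the quotient of $\Pic E$ by the class of $\tau p-p$, which does not depend on $p$. Write $\equiv$ for equality in $\Pic_\tau$. Degrees are well defined on $\Pic_\tau$, and $p\equiv q$ means that $p$ and $q$ lie on the same orbit.

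\begin{definition}\label{def:Gamma}
For a nonzero right ideal $I$ of $A=R^\circ$, let $\bd_I$ be the effective divisor such that $(\gr I)_n=H^0(E,\sM_n(-\bd_I))t^n$ for $n\gg0$. Let $\Gamma(R)\subseteq\Pic_\tau$ be the subgroup generated by all the $\bd_I$. A point $q$ is \emph{generic for $R$} if no positive multiple of $q$ lies in $\Gamma(R)$.
\end{definition}

The inclusion $(\gr I)_n\subseteq H^0(E,\sM_n(-\bd_I))t^n$ holds for all $n$. We have $\bd_I=0$ if and only if $\dim A/I<\infty$. For a line module $L=R/J$ we have $\bd_{J^\circ}=\Div L$.

\begin{lemma}\label{lem:Gamma}
Let $\bp=\sum p_i$ and $A'=R(\bp)^\circ$.
\begin{enumerate}
\item If $I$ is a nonzero right ideal of $A'$, then $\bd_I$ and $\bd_{IA}$ agree away from the orbits of the $p_i$.
\item $\Gamma(R(\bp))+\sum\ZZ p_i=\Gamma(R)+\sum\ZZ p_i$.
\item If $T$ is a Sklyanin elliptic algebra of class $h$, then $\Gamma(T)\subseteq\ZZ h$.
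\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\oo$ be any other orbit. Choose $j\in I$ of large degree $n$ whose leading coefficient generates $\sM_n(-\bd_I)$ along $\oo$. By Lemma~\ref{lem:principal}, $j\in IA\subseteq jA_\oo$. So $\bar j\in\gr(IA)\subseteq\bar jB_\oo$, and the two divisors agree on $\oo$.

(2) The inclusion $\subseteq$ follows from (1). Conversely, let $I$ be a nonzero right ideal of $A$. Clearing the denominators of its generators gives $cI=I'A$ for some $0\neq c\in A'$ and some right ideal $I'$ of $A'$. Then $\bd_I\equiv\bd_{I'A}-\bd_{cA}$. Apply (1) to $I'$ and to $cA'$.

(3) Let $I\subseteq T^\circ$ be a nonzero right ideal, and put $\wt I=\bigoplus_nI_{\leq n}g^n\subseteq T$. Let $N$ be $S/\wt IS$ modulo its $g$-torsion. Then $N^{(3)}=T/\wt I$, so $N/Ng$ corresponds to $\sO_{\bd_I}$ in $\coh E$. A finite graded free resolution of $N$ over $S$ stays exact modulo $g$. Taking determinants writes $\bd_I$ as an integral combination of the sheaves $\sL^{\sigma^i}$. Each of these is congruent to $h$, because $\deg\sL=3$ and $\sigma^3=\tau$.
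\end{proof}

In particular $\Gamma(T(\bp))$ is finitely generated, whereas $\Pic_\tau$ is not. So some point of $E$ is not the divisor of any line module over $T(\bp)$, and \emph{$T(\bp)$ is not a cone}.

\begin{lemma}\label{lem:where}
Let $T$ be a Sklyanin elliptic algebra of class $h$, and let $\bp=p_1+\dots+p_n$ with $0\leq n\leq4$. If $r$ is the divisor of a line module over $T(\bp)$, then either $r\equiv p_i$ for some $i$, or $r\equiv h-p_i-p_j$ for some $i\neq j$. In particular, $T$ has no line modules.
\end{lemma}

\begin{proof}
Suppose that $r\not\equiv p_i$ for all $i$. Let $J$ be the ideal of the line module, and put $I=J^\circ T^\circ$. Then $\gr I$ contains $H^0(E,\sL_3(-\bp-r))t$, and this sheaf is globally generated. So $\bd_I\leq\bp+r$. By Lemma~\ref{lem:Gamma}, $\bd_I\geq r$ and $\bd_I\in\ZZ h$. As $1\leq\deg\bd_I\leq5$, it follows that $\bd_I=r+p_i+p_j\equiv h$.
\end{proof}

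\begin{proposition}\label{prop:cancel}
Let $R$ have degree at least $4$ and let $q$ be generic for $R$. Then $L_q$ is the only line module over $R(q)$ whose divisor is on the orbit of $q$. Consequently, if $R(q)\cong_ER'(q')$ with $q'\equiv q$, then $R\cong_ER'$.
\end{proposition}

\begin{proof}
Put $A'=R(q)^\circ$. Lemma~\ref{lem:Gamma}(1) and the genericity of $q$ give the following statement.
\begin{equation}\label{finite}
\text{If $0\neq I\subseteq A'$ and $\bd_I$ is supported on the orbit of $q$, then $\dim A/IA<\infty$.}
\end{equation}

We first show that the left module $(L_q^\vee)^\circ$ has no nonzero finite-dimensional factor. Otherwise it has a simple one, say $G$. Write the dual right module as $G^*=A'/I$, so that $\bd_I=0$. Then $G^*\otimes_{A'}(L_q^\vee)^\circ\neq0$. But $A/IA=G^*\otimes_{A'}A$ maps onto
\[
G^*\otimes_{A'}(A/A')\cong\bigoplus_{i\geq1}G^*\otimes_{A'}(L_q^\vee)^\circ,
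\]
which contradicts \eqref{finite}.

Now let $L=R(q)/J$ be a line module with $\Div L\equiv q$, and take $\wt J$ from Proposition~\ref{prop:blowup}(3). Since $\wt J^\circ\supseteq J^\circ A$, the module $A/\wt J^\circ$ is finite-dimensional by \eqref{finite}. So the submodule $(\wt J^\circ\cap A')/J^\circ$ of $L^\circ$ is nonzero. It is the kernel of the map $\wt J^\circ/J^\circ\to A/A'$ between direct sums of copies of $L_q^\circ$. As $L_q^\circ$ is cyclic with endomorphism ring $\kk$, this kernel is again such a direct sum. Therefore $\uHom(L_q,L)\neq0$.

Dualising gives a nonzero map $L^\vee\to L_q^\vee$. Both modules are $2$-critical, so the map is injective and its cokernel has Gelfand--Kirillov dimension at most one. By the previous step, it induces an isomorphism $(L^\vee)^\circ\cong(L_q^\vee)^\circ$. Thus $\uHom(L_q^\vee,L^\vee)\neq0$, and so $\uHom(L,L_q)\neq0$. Proposition~\ref{prop:lines}(3) now shows that $\Div L=\Div L_q$ and that there is a nonzero map $L\to L_q$ of degree zero. This is an isomorphism. The last assertion follows from Proposition~\ref{prop:blowup}(2).
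\end{proof}

\section{Elliptic algebras of small degree}\label{LOW}

In this section we classify the elliptic algebras of degree at most $5$ and deduce a form of the Cremona transformation. Fix $B=B(E,\sM,\tau)$. Let $\PP(H)$ be the weighted projective space in which $H_m$ has weight $m$. The first lemma is a standard normal form argument; compare \cite[\S2]{Ra}.

\begin{lemma}\label{lem:kappa}
To each elliptic algebra $R$ with $R/gR=B$ one can attach $\kappa(R)\in H$ so that the following hold.
\begin{enumerate}
\item Replacing $g$ by $c^{-1}g$ multiplies the component of $\kappa(R)$ in $H_m$ by $c^m$.
\item $\kappa(R)=0$ if and only if $R$ is a cone. Two other algebras are isomorphic over $E$ if and only if they define the same point of $\PP(H)$.
\item $\kappa$ is a morphism on any flat family of such algebras over a variety, and it commutes with extension of the base field.
\end{enumerate}
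\end{lemma}

\begin{proof}
Let $\mathsf C^i_m$ be the space of Hochschild $i$-cochains of degree $-m$, with differential $\partial$. For $m\geq1$ we have $\mathsf C^0_m=0$, so $\partial$ is injective on $\mathsf C^1_m$ by Proposition~\ref{prop:HH}. Choose a decomposition
\[
\mathsf C^2_m=\partial\mathsf C^1_m\oplus H_m\oplus\mathsf D_m
\]
in which the first two summands make up the cocycles. The cochain complex is dual to a complex of vector spaces, and we take the decomposition dual to a splitting of that complex. Then each coordinate of a projection, or of $\partial^{-1}$, is a finite linear combination of coordinates.

Any other section in \eqref{mu} has the form $a\mapsto\varsigma(a)+\sum_{m\geq1}\varsigma(\gamma_m(a))g^m$ with $\gamma_m\in\mathsf C^1_m$. Passing to it changes $\mu_m$ by $\partial\gamma_m$ plus an expression in the $\gamma_i$ and $\mu_i$ with $i<m$. By induction on $m$, there is a unique section for which $\mu_m\in H_m\oplus\mathsf D_m$ for all $m\geq1$. Let $\kappa(R)$ consist of the $H_m$-components of these $\mu_m$.

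Associativity expresses $\partial\mu_m$ in terms of the $\mu_i$ with $i<m$, and $\partial$ is injective on $\mathsf D_m$. So $\kappa(R)$ determines every $\mu_m$, and hence determines $R$. Rescaling $g$, or the identification of $R/gR$ with $B$, multiplies $\mu_m$ by the $m$th power of a scalar. This proves (1) and (2). In a family, a section $\varsigma$ exists locally on the base, and each coordinate of $\kappa$ is a polynomial in finitely many coordinates of the $\mu_i$. This proves (3).
\end{proof}

\begin{notation}\label{not:Y}
Suppose that $d\leq9$ and put $n=9-d$. Fix one Sklyanin elliptic algebra $T$, with sheaf $\sL_3$, and let $\theta_x$ denote translation by $x$. Let
\[
Y=\Bigl\{(x,p_1,\dots,p_n)\in E^{n+1}:\ (\theta_x^*\sL_3)\bigl(-\textstyle\sum p_i\bigr)\cong\sM\Bigr\}.
\]
If $n\geq1$ we can solve for $p_n$, so $Y\cong E^n$. For $y=(x,p_1,\dots,p_n)\in Y$, write $\bp=\sum p_i$ and $h=[\theta_x^*\sL]$. Let $R_y$ be the blowup at $\bp$ of the Sklyanin elliptic algebra of class $h$. Every Sklyanin blowup with sheaf $\sM$ arises in this way.
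\end{notation}

Pulling back by $\theta_x$ identifies $R_y$ with the subalgebra $T(\theta_x\bp)$ of the fixed algebra $T$. The degree one parts of these subalgebras form a subbundle of $T_1\otimes\sO_Y$. The Hilbert series of $R_y$ is constant, so the multiplication maps have constant rank and the $R_y$ form a flat family. Locally on $Y$, the isomorphism with $\sM$ can be chosen algebraically. No $R_y$ is a cone, so Lemma~\ref{lem:kappa} gives a morphism
\[
\Phi:Y\to\PP(H),\qquad y\mapsto[\kappa(R_y)].
\]

\begin{theorem}\label{thm:low}
The morphism $\Phi$ is finite, and it is surjective if $d\leq5$. Hence an elliptic algebra of degree at most $5$ is either a cone or isomorphic over $E$ to some $T(\bp)$.
\end{theorem}

\begin{proof}
Suppose that a fibre of $\Phi$ contains a complete curve. The projection $Y\to E^n$ is finite, so some $p_i$ is nonconstant on the curve and takes every value there. Now $\tau p_i$ is the divisor of a line module over $R_y$. Thus a single algebra $R_y$ has line modules with every divisor, which contradicts Lemma~\ref{lem:Gamma}. So $\Phi$ is finite. If $d\leq5$, then $\dim\PP(H)\leq9-d=\dim Y$ by Proposition~\ref{prop:HH}, and $\Phi$ is surjective.
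\end{proof}

Suppose now that $\kk$ is uncountable and that $n\geq1$. Then $Y$ is not a countable union of proper closed subsets, and \emph{very general} means outside such a union. Call $y\in Y$ \emph{independent} if $h,p_1,\dots,p_n$ are linearly independent over $\ZZ$ in $\Pic_\tau$.

A very general $y$ is independent. Indeed, a relation in $\Pic_\tau$ cuts out countably many closed subsets of $Y$. If one of them is all of $Y$, then eliminating $p_n$ shows that the relation is a multiple of $3h-\sum p_i$. This class has nonzero degree, so the relation is trivial.

\begin{proposition}\label{prop:cremona}
Assume that $\kk$ is uncountable. Let $T$ be a Sklyanin elliptic algebra of class $h$, and let $p_1,p_2,p_3\in E$ be arbitrary. Then
\[
T(p_1+p_2+p_3)\cong_ET'(p'_1+p'_2+p'_3)
\]
for a Sklyanin elliptic algebra $T'$ and points $p_i'$ with $p'_3\equiv h-p_1-p_2$.
\end{proposition}

\begin{proof}
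We first work with an arbitrary $\sM$ of degree $5$. Then $\Phi:Y\to\PP^4$ is a finite surjection of smooth varieties, so it is flat, say of degree $N$. Call $y'\in Y$ an \emph{$l$-partner} of $y$ if
\[
\Phi(y')=\Phi(y),\qquad p'_l\equiv p_l,\qquad p'_i\equiv h-p_j-p_k\ \text{ whenever }\{i,j,k,l\}=\{1,2,3,4\}.
\]
We claim that every $y$ has a $4$-partner.

Summing the classes of $\bp$ over the fibres of $\Phi$, with multiplicities, gives a morphism $\PP^4\to\Pic^{4N}E$. It is constant, say with value $c$. Let $y$ be very general. Then $N\bp\not\equiv c$, and every point in the fibre through $y$ is independent. So this fibre contains a point $y'$ with $\bp'\not\equiv\bp$. Let $\Lambda\cong\ZZ^5$ be the span of $h$ and the $p_i$ in $\Pic_\tau$.

By Lemma~\ref{lem:where}, each $p'_i$ is congruent to some $p_j$ or to some $h-p_j-p_k$. The same holds with $y$ and $y'$ interchanged. Since $\bp'\not\equiv\bp$, the $p'_i$ are not a permutation of the $p_i$ in $\Pic_\tau$. Hence at least one $p'_i$ is of the second kind, and some $p_i$ is congruent to $h'-p'_j-p'_k$. In particular $h'\in\Lambda$. As $3h'-\bp'\equiv\sM\equiv3h-\bp$, it follows that
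\[
\bp'-\bp\in3\Lambda.
\]
The coefficient of $h$ shows that exactly three of the $p'_i$ are of the second kind. Let the fourth be congruent to $p_l$. The three pairs $\{j,k\}$ are the edges of a graph on $\{1,2,3,4\}$. The coefficient of $p_i$ shows that each vertex $i\neq l$ has valency congruent to $2$ modulo $3$. The valencies sum to $6$, so the graph is the triangle that avoids $l$. After reordering its points, $y'$ is an $l$-partner of $y$.

Fix $l$ and the four powers of $\tau$ implicit in the congruences. The set of $y$ having such a partner is closed, since $Y$ is complete. There are countably many of these sets, and they contain every very general point, so one of them is $Y$. Permuting the $p_i$ preserves $\Phi$, so we may take $l=4$. This proves the claim.

Given $T$ and $p_1,p_2,p_3$, choose $p_4$ generic for $T(p_1+p_2+p_3)$. This is possible because the group $\Gamma$ of that algebra is countable. Apply the claim to $T(p_1+\dots+p_4)$, and then remove the fourth point by Proposition~\ref{prop:cancel}.
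\end{proof}

\section{The classification}\label{CLASS}

In this section we prove Theorem~\ref{intro2} and Corollary~\ref{intro3}. The method is to blow up general points until Theorem~\ref{thm:low} applies, and then to remove them one at a time.

\begin{theorem}\label{thm:class}
Let $R$ be an elliptic algebra of degree $d$ that is not a cone. Then $d\leq9$, and one of the following holds.
\begin{enumerate}
\item $R\cong_ET(\bp)$ for a Sklyanin elliptic algebra $T$.
\item $d=8$ and $R$ has no line modules. In this case each $R(q)$ has the form $T(p_1+p_2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:low} we may assume that $d\geq6$. We first treat $d\neq8$. Here we may assume that $\kk$ is uncountable. Indeed, $\kappa$ commutes with base extension, and a $\kk$-point that lies in $\Phi(Y)$ after base extension already lies in $\Phi(Y)$.

By Lemma~\ref{lem:cone}, no blowup of $R$ of degree at least $5$ is a cone. Those of degree $5$ therefore have the form $T(\bp)$. By Lemma~\ref{lem:Gamma}, $\Gamma(R)$ is countable, so there are points generic for $R$.

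\emph{Degrees $6$ and $7$.} Let $q$ be generic for $R$. By induction on $d$, we have $R(q)\cong_ET(\bp)$ with $\deg\bp\in\{3,4\}$. Apply Lemma~\ref{lem:where} to $L_q$. After reordering, either $q\equiv p_3$ or $q\equiv h-p_1-p_2$. In the second case, Proposition~\ref{prop:cremona} lets us replace $T$ and $p_1,p_2,p_3$ so that the first case holds. Then $R\cong_ET(\bp-p_3)$ by Proposition~\ref{prop:cancel}.

\emph{Degree $9$.} Choose $q_1,q_2$ linearly independent in $\Pic_\tau/\Gamma(R)$. By Lemma~\ref{lem:Gamma}(2), each is generic for $R$ and for the blowup of $R$ at the other. The degree $7$ case gives $R(q_1+q_2)\cong_ET(p_1+p_2)$. By Lemma~\ref{lem:where}, each $q_i$ is congruent to $p_1$, $p_2$ or $h-p_1-p_2$. Since $q_1\not\equiv q_2$, we may renumber so that $q_2\equiv p_2$. Proposition~\ref{prop:cancel} gives $R(q_1)\cong_ET(p_1)$. Then $q_1\equiv p_1$ by Lemma~\ref{lem:where}, and so $R\cong_ET$.

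\emph{Degrees greater than $9$.} A blowup of $R$ of degree $9$ would be a Sklyanin elliptic algebra with an exceptional line module. This contradicts Lemma~\ref{lem:where}.

\emph{Degree $8$.} Now $\kk$ is arbitrary again. If $R$ has a line module, then $R=\wt R(q)$ by Theorem~\ref{thm:contract}. The algebra $\wt R$ has degree $9$ and is not a cone, so it is Sklyanin and (1) holds. Otherwise (2) holds, by the degree $7$ case.
\end{proof}

The three cases of Theorem~\ref{intro2} are disjoint. Indeed, $T(\bp)$ is never a cone, while cones and the algebras $T(p)$ have line modules.

\begin{proof}[Proof of Corollary~\ref{intro3}]
A blowdown of $R$ is not a cone, since blowups of cones are cones. Each contraction raises the degree by one, so there are at most $9-d$ of them. By Theorem~\ref{thm:contract}, the last algebra has no line modules. By Theorem~\ref{thm:class} it is Sklyanin or a quadric. Birationality follows from that theorem and Proposition~\ref{prop:blowup}(1).
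\end{proof}

It remains to identify the quadrics. Assume that $\chr\kk\neq2$. Fix a translation $\alpha$ with $\alpha^2=\tau$, and let $\sL'$ be invertible of degree $4$. The four-dimensional Sklyanin algebra $\mathbb A=\mathbb A(E,\sL',\alpha)$ is noetherian of global dimension $4$, with Hilbert series $(1-s)^{-4}$. It has a two-dimensional space $Z$ of central elements of degree $2$, spanned by a regular sequence, with $\mathbb A/(Z)=B(E,\sL',\alpha)$ \cite{SS,ST}.

For $\Omega\in\PP(Z)$, the ring $\mathbb A/(\Omega)$ is a \emph{Van den Bergh quadric}. Its Veronese ring $\mathsf Q_\Omega=(\mathbb A/(\Omega))^{(2)}$ is an elliptic algebra of degree $8$, with sheaf $\sL'_2=\sL'\otimes\sL'^\alpha$.

\begin{proposition}\label{prop:quadric}
If $\chr\kk\neq2$, then the elliptic algebras of degree $8$ with no line modules are, up to isomorphism, the algebras $\mathsf Q_\Omega$.
\end{proposition}

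\begin{proof}
A line module over $\mathsf Q_\Omega$ would induce a finitely generated graded $\mathbb A$-module $N$ with $\dim N_{2m}=m+1$. A finite free resolution shows that $\dim N_m$ is eventually polynomial in $m$. It would equal $m/2+1$, which is not an integer for odd $m$. So $\mathsf Q_\Omega$ has no line modules, and in particular it is not a cone.

Conversely, let $R$ have degree $8$ and no line modules. We must show that $\kappa(R)$ is attained by one of the families $T(p)$ or $\mathsf Q_\Omega$. As before, we may assume that $\kk$ is uncountable. Choose $q$ generic for $R$ and write $R(q)\cong_ET(p_1+p_2)$. If $q\equiv p_i$, then $R$ would be a one-point blowup of $T$ by Proposition~\ref{prop:cancel}. So $q\equiv h-p_1-p_2$ by Lemma~\ref{lem:where}.

Let $\sM$ now denote the sheaf of $R(q)$, and take $\Phi:Y\to\PP(H)$ for this sheaf. Here $\dim Y=2$ and $H=H_1$. Exactly as in Notation~\ref{not:Y}, the blowups $\mathsf Q_\Omega(q')$ with sheaf $\sM$ form a flat family over
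\[
Y'=\{(\Omega,x,q'):(\theta_x^*\sL'_2)(-q')\cong\sM\}\cong\PP^1\times E.
\]
By Lemma~\ref{lem:cone} none is a cone. We obtain a morphism $\Phi':Y'\to\PP(H)$, whose image lies in $\Phi(Y)$ by Theorem~\ref{thm:class}.

We check that $\Phi'$ is finite. On a contracted irreducible curve the point $q'$ is constant, as in the proof of Theorem~\ref{thm:low}. So the curve is $\PP^1\times\{x\}$. Given $0\neq\lambda\in Z^*$, take $\Omega=\ker\lambda$, and let $g$ be the image of any $z\in Z$ with $\lambda(z)=1$. By Lemma~\ref{lem:kappa}, $\kappa$ is then a morphism $Z^*\smallsetminus\{0\}\to H_1\smallsetminus\{0\}$ that is homogeneous of degree one. Such a map is linear and injective, so the curve is not contracted. Thus $\Phi'$ is finite and $\Phi'(Y')=\Phi(Y)$.

Let $y\in Y$ be independent, and write $R_y\cong_E\mathsf Q_\Omega(q')$. If $q'\equiv p_i$, then Proposition~\ref{prop:cancel} would make $\mathsf Q_\Omega$ a one-point blowup, which has a line module. Hence $q'\equiv h-p_1-p_2$. For each $\nu\in\ZZ$, consider the set of $y$ for which there is $y'\in Y'$ with $\Phi'(y')=\Phi(y)$ and $q'=\tau^\nu(h-p_1-p_2)$. These sets are closed and cover the independent points, so one of them is $Y$. In particular $R(q)\cong_E\mathsf Q_\Omega(q')$ with $q'\equiv q$. By Proposition~\ref{prop:cancel}, $R\cong_E\mathsf Q_\Omega$.
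\end{proof}

\section{Smoothness}\label{SMOOTH}

Let $R$ have degree at least $4$. By \cite[Theorem~9.1]{RSS}, $\qgr R(q)$ is smooth if and only if $\qgr R$ is smooth and $\pdim L_q^\circ<\infty$. By \cite[Lemma~6.9]{RSS}, this projective dimension is either $1$ or infinite. So Theorem~\ref{intro4} is a consequence of the following result.

\begin{theorem}\label{thm:smooth}
The $R(q)^\circ$-module $L_q^\circ$ has projective dimension $1$ if and only if $R$ has no line module with divisor $\tau q$.
\end{theorem}

\begin{proof}
Write $J=J_q$, $J^*=\uHom_{R(q)}(J,R(q))$ and $F=\uEnd_{R(q)}(J)=R(\tau q)$. By Proposition~\ref{prop:blowup}(2), $J^*\subseteq R$ and $J^*_1=R_1$. The ideal $JJ^*$ of $F$ contains $J$. By the dual basis lemma, $J^\circ$ is projective if and only if $(JJ^*)^\circ=F^\circ$.

As a left $F$-module, $R/F$ is a sum of shifts of a left line module, with one generator in each positive degree. The left ideal $J$ kills $(R/F)_1$, and $\hilb F/J=(1-s)^{-2}$. Hence
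\begin{equation}\label{RF}
R/F\cong\bigoplus_{i\geq1}(F/J)[-i].
\end{equation}

Given a character $\chi:F^\circ\to\kk$, put $V=\{v\in F_1:\chi(vg^{-1})=0\}$ and $N_\chi=R/VR$. Then $F_1=V\oplus\kk g$, $F/VF\cong\kk[g]$ and $N_\chi/N_\chi g\cong M_{\tau q}$. Each layer $N_\chi g^i/N_\chi g^{i+1}$ is a factor of the shift of the preceding one. So either $N_\chi$ is a line module with divisor $\tau q$, or some layer is finite-dimensional and $\dim N_\chi^\circ<\infty$. Tensoring \eqref{RF} with $\chi$ gives an exact sequence
\[
\kk\to N_\chi^\circ\to\bigoplus_{i\geq1}\kk/\chi(J^\circ)\to0.
\]
Therefore $N_\chi$ is a line module if and only if $\chi(J^\circ)=0$.

Suppose that $J^\circ$ is not projective. We have $\ov J_1B_1=H^0(E,\sM_2(-q-\tau q))t^2=\ov F_2$, and $\ov J_1$ has codimension one in $\ov F_1$. So $F/(JJ^*+gF)$ has dimension at most $2$. The nonzero algebra $F^\circ/(JJ^*)^\circ$ then also has dimension at most $2$, and so it has a character $\chi$. Since $\chi(J^\circ)=0$, the module $N_\chi$ is a line module with divisor $\tau q$.

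Conversely, let $R/J'$ be a line module with divisor $\tau q$. Then $F_1=J'_1\oplus\kk g$ and $F/J'_1F\cong\kk[g]$. This defines a character $\chi$ with $N_\chi=R/J'$. Hence $\chi(J^\circ)=0$, that is, $J^\circ\subseteq(J'_1F)^\circ$. It follows that $(JJ^*)^\circ\subseteq J'^\circ$, which does not contain $1$. So $J^\circ$ is not projective.
\end{proof}

\section*{Index of notation}

\begin{center}
\small
\begin{tabular}{ll@{\qquad}ll}
$K$, $Q$, $M^\circ$, $\cong_E$ & Section~\ref{BASIC} & $\wh Q$, $\wh B_\oo$, $A_\oo$ & Section~\ref{DOWN}\\
$R(\bp)$, $L_q$, $J_q$ & Proposition~\ref{prop:blowup} & $\Pic_\tau$, $\equiv$ & Section~\ref{DIV}\\
$T$, $h$ & Example~\ref{eg:skl} & $\bd_I$, $\Gamma(R)$, generic & Definition~\ref{def:Gamma}\\
$B_\oo$, $C_\oo$, $\res_\oo$, $\tr_\oo$ & Notation~\ref{not:orbit} & $\kappa$, $Y$, $R_y$, $\Phi$ & Section~\ref{LOW}\\
$H_m$, $H$ & Proposition~\ref{prop:HH} & $\mathsf Q_\Omega$ & Section~\ref{CLASS}
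\end{tabular}
\end{center}

\begin{thebibliography}{IOSV}

\bibitem[Ar]{Ar} M. Artin, \emph{Some problems on three-dimensional graded domains}, in: Representation theory and algebraic geometry, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.

\bibitem[ATV]{ATV} M. Artin, J. Tate and M. Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, in: The Grothendieck Festschrift, Vol.~I, Birkh\"auser, 1990, 33--85.

\bibitem[AV]{AV} M. Artin and M. Van den Bergh, \emph{Twisted homogeneous coordinate rings}, J. Algebra 133 (1990), 249--271.

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Noncommutative del Pezzo surfaces and Calabi--Yau algebras}, arXiv:0709.3593.

\bibitem[IOSV]{IOSV} C. Ingalls, S. Okawa, S. J. Sierra and M. Van den Bergh, work in progress, announced in the lecture \emph{Blowing down noncommutative cubic surfaces}, Recent Developments in Noncommutative Algebraic Geometry, April 2024.

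\bibitem[Mu]{Mu} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. (4) 4 (1971), 181--192.

\bibitem[Pi]{Pi} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\bibitem[PV]{PV} D. Presotto and M. Van den Bergh, \emph{Noncommutative versions of some classical birational transformations}, arXiv:1410.5207.

\bibitem[Ra]{Ra} E. M. Rains, \emph{Filtered deformations of elliptic algebras}, arXiv:2107.13540.

\bibitem[Ro]{Ro} D. Rogalski, \emph{Blowup subalgebras of the Sklyanin algebra}, Adv. Math. 226 (2011), 1433--1473.

\bibitem[RSS1]{RSSblowup} D. Rogalski, S. J. Sierra and J. T. Stafford, \emph{Noncommutative blowups of elliptic algebras}, Algebr. Represent. Theory 18 (2015), 491--529; arXiv:1308.2216.

\bibitem[RSS2]{RSS} D. Rogalski, S. J. Sierra and J. T. Stafford, \emph{Ring-theoretic blowing down: I}, J. Noncommut. Geom. 11 (2017), 1465--1520; arXiv:1603.08128.

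\bibitem[RSS3]{RSSmin} D. Rogalski, S. J. Sierra and J. T. Stafford, \emph{Some noncommutative minimal surfaces}, arXiv:1807.09889.

\bibitem[RSS4]{RSSII} D. Rogalski, S. J. Sierra and J. T. Stafford, \emph{Ring-theoretic blowing down II: Birational transformations}, arXiv:2107.01991.

\bibitem[SS]{SS} S. P. Smith and J. T. Stafford, \emph{Regularity of the four dimensional Sklyanin algebra}, Compositio Math. 83 (1992), 259--289.

\bibitem[ST]{ST} S. P. Smith and J. Tate, \emph{The center of the $3$-dimensional and $4$-dimensional Sklyanin algebras}, $K$-Theory 8 (1994), 19--63.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Blowing up of non-commutative smooth surfaces}, Mem. Amer. Math. Soc. 154 (2001), no.~734.

\end{thebibliography}

\end{document}
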